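\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fF}{{\mathfrak F}}
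\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\End}{\on{End}}
\newcommand{\gr}{\on{gr}}
\newcommand{\rad}{\on{rad}}
\newcommand{\op}{{\mathrm{op}}}
\newcommand{\eu}{{\mathrm{eu}}}
\newcommand{\triv}{{\mathrm{triv}}}
\newcommand{\Waff}{W^{\mathrm{aff}}}
\newcommand{\Htr}{\bH^{\mathrm{tr}}}
\newcommand{\Hrat}{\bH^{\mathrm{rat}}}

\begin{document}

\title[Character sheaves and Koszul duality]{Character Sheaves for Graded Lie Algebras: Koszul Duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hecke algebras which classify cuspidal character sheaves on a cyclically graded Lie algebra are the Yoneda algebras of finite dimensional modules over degenerate double affine Hecke algebras. For stable gradings this is part of a Koszul duality between the abelian category generated by the character sheaves and category $\cO$. We deduce, uniformly in all types, that the principal block of the Hecke algebra of the little Weyl group of a stable inner grading is a Yoneda algebra of finite dimensional modules over the rational Cherednik algebra of the Weyl group.
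\end{abstract}


\maketitle

\tableofcontents

\section{Introduction}

In this paper we relate the two kinds of algebras that govern character sheaves on $\bZ/m\bZ$-graded Lie algebras: Hecke algebras of complex reflection groups, and degenerate double affine Hecke algebras (DAHA's). We show that the former are Ext algebras of modules over the latter.

Let $G$ be an almost simple simply connected complex group with an automorphism $\theta$ of order $m$. Let $\fg=\bigoplus_{i\in\bZ/m\bZ}\fg_i$ be the resulting grading, let $K=G^\theta$, and let $\cN_{-1}$ be the nilpotent cone of $\fg_{-1}$. The character sheaves on $\fg_1$ are the Fourier transforms of the simple objects of
\[
\cP=\on{Perv}_K(\cN_{-1}).
\]
They have been studied in two ways.

The first way is due to Vilonen and Xue~\cite{VX1}. For a stable grading they consider the nearby cycle sheaves $P_\chi\in\cP$ of~\cite{GVX} and describe their Fourier transforms in terms of Hecke algebras at roots of unity. In particular, if we set
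\[
\cH_\chi=\End(P_\chi)^{\op},
\]
then for the trivial character $\cH_\chi$ is a Hecke algebra $\cH_{W_\fa}$ of the little Weyl group $W_\fa$, a complex reflection group. The parameters are determined in~\cite{VX1,X}, and some unstable gradings are treated in~\cite{VX2}. Liu, Tsai, Vilonen and Xue~\cite{LTVX} defined the $P_\chi$ for all gradings and proved that the simple $\cH_\chi$-modules classify the cuspidal character sheaves.

The second way is due to Vasserot~\cite{Va}, Lusztig and Yun~\cite{LY1,LY3}, and Liu~\cite{Liu}. It classifies all character sheaves by the simple objects of a category $\cO$ of modules over a product $\bH$ of DAHA's. By~\cite{LTVX} the cuspidal ones correspond to the finite dimensional modules. One thus obtains a bijection, anticipated in the introduction of~\cite{VX1},
\begin{equation}\label{bijection}
\bigsqcup_\chi\on{Irr}\cH_\chi\ \longleftrightarrow\ \{\text{finite dimensional simple modules in }\cO\},\qquad \pi\mapsto L_\pi .
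\end{equation}
This bijection does not come from an equivalence of module categories. For $SL(2)$ and $m=2$ we have $\cH_{W_\fa}=\bC[x]/(x-1)^2$, whereas the corresponding $\bH$-module has no self-extension. So one would like to know what the algebra $\cH_\chi$ itself means for the DAHA.

Our first result answers this question for every grading. Let $F_\chi$ be the direct sum of the modules $L_\pi$, $\pi\in\on{Irr}\cH_\chi$, each taken $\dim\pi$ times. We prove in Theorem~\ref{thm-yoneda} that there is an isomorphism of algebras
\begin{equation}\label{intro-main}
\Ext^*_{\bH}(F_\chi,F_\chi)\ \cong\ \cH_\chi .
\end{equation}
Moreover, the derived category of complexes with finite dimensional cohomology in $\cO$ is the category of perfect dg modules over $\prod_\chi\cH_\chi$, graded by~\eqref{intro-main} and with zero differential.

Our second result concerns stable gradings and, more generally, gradings for which some element of $\fg_1$ has a finite stabilizer in $K$. Here we can treat all character sheaves at once. We prove in Theorems~\ref{thm-koszul} and~\ref{thm-duality} that $\cP$ and $\cO$ are Koszul and are Koszul dual to each other. Thus, if $L$ is the sum of all simple objects of $\cO$, then
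\[
\on{Perv}_K(\cN_{-1})\ \simeq\ \Ext^*_\bH(L,L)\text{-mod}.
\]
This yields a formula, in terms of local intersection cohomology of nilpotent orbits, for all Ext groups between simple objects of $\cO$ and for the radical layers of the nearby cycle sheaves.

Our third result concerns the rational Cherednik algebra $\Hrat$ of the Weyl group $W$ of $G$ at the parameter $1/m$, where $m$ is the order of a stable inner automorphism. We prove in Theorem~\ref{thm-rational} that the finite dimensional simple $\Hrat$-modules linked to the spherical one have as their Yoneda algebra the principal block of $\cH_{W_\fa}$, up to Morita equivalence. For instance, in type $E_8$ the parameter $1/2$ gives the principal block of the Iwahori--Hecke algebra of $W$ at $q=-1$. The parameters $1/3$, $1/4$, $1/5$ give principal blocks of Hecke algebras of the exceptional groups $G_{32}$, $G_{31}$, $G_{16}$.

The last result is an instance of level-rank duality. For the groups $G(l,1,n)$, a Koszul duality between categories $\cO$ of rational Cherednik algebras was conjectured by Chuang and Miyachi and follows from~\cite{RSVV,Lo}. The methods used there are special to this family of groups. Trinh and Xue~\cite{TX} conjecture a derived equivalence, in all types, between blocks of the rational categories $\cO$ of $W$ and of $W_\fa$. A Koszul duality of this kind should exchange the finite dimensional modules on one side with the projective object representing the KZ functor on the other. It therefore predicts an isomorphism like~\eqref{intro-main}, the Koszul dual form of Soergel's Endomorphismensatz~\cite{So}. This isomorphism is what we prove. We do not prove the conjecture of~\cite{TX} itself: our duality of whole categories involves the trigonometric category $\cO$ and not the rational one.

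The proofs rest on the main theorems of~\cite{LTVX} and~\cite{Liu}, and add no case-by-case analysis. Deriving linear resolutions from purity is an idea of Beilinson, Ginzburg and Soergel~\cite{BGS}. The projective objects that we need are summands of invariant systems of differential equations of the kind studied in~\cite{HK,BNS,VX2}, and their projectivity in abelian categories is a theme of~\cite{BNS}. The point here is that they have no higher Ext groups in the equivariant derived category. The closest earlier argument known to us is Webster's proof of Koszul duality between Higgs and Coulomb categories $\cO$~\cite{We}, in which flatness of a moment map plays a similar role. A $\bZ$-graded example of such a duality was worked out by Cunningham and Steele~\cite{CS}.

Here is the plan of the paper. Section 2 states the results that we quote. In section 3 we use weights to turn radical filtrations of perverse sheaves into projective resolutions. In section 4 we construct projective perverse sheaves and prove that $\cP$ is Koszul. Section 5 contains the theorems on DAHA's, and section 6 the application to rational Cherednik algebras.

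\section{Preliminaries}

Varieties and coefficients are complex unless stated otherwise. Modules are left modules. For an object $M$ of finite length in an abelian category we write $\gr_nM=\rad^nM/\rad^{n+1}M$.

\subsection{Graded Lie algebras}\label{ssec-graded}

We keep the notation of the introduction. The group $K$ is connected and reductive, and we identify $\fg_{-1}^*$ with $\fg_1$ by the Killing form. Let $\fa\subset\fg_1$ be a Cartan subspace and let $r=\dim\fa$. By~\cite{Vin} we have
\[
\bC[\fg_{-1}]^K=\bC[f_1,\dots,f_r]
\]
with $f_j$ homogeneous of degree $d_j>0$, and $\cN_{-1}$ is the zero set of the $f_j$. Every fiber of $\fg_{\pm1}\to\fg_{\pm1}/\!\!/K$ has codimension $r$ and consists of finitely many orbits.

We call the grading {\em locally free} if some element of $\fg_1$ has a finite stabilizer in $K$. By the above this is equivalent to
\begin{equation}\label{locally-free}
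\dim\fg_{-1}=\dim K+r .
\end{equation}
The grading is {\em stable} if such an element can be chosen semisimple.

Each $e\in\cN_{-1}$ belongs to an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\fg_0$ and $f\in\fg_1$, see~\cite[\S2.3]{LY1}. Let $\lambda_e:\bG_m\to K$ be the cocharacter given by $h$. It acts on $e$ with weight $2$, on $Z_\fg(e)$ with weights $\geq0$, and on $Z_\fg(f)$ with weights $\leq0$.

Let $D=D^b_K(\cN_{-1})$ be the equivariant derived category, with heart $\cP$. We write $\Hom^k(M,N)=\Hom_D(M,N[k])$, and $\fF$ for the Fourier transform. Let $S_i$, $i\in\Pi$, be the finitely many simple objects of $\cP$. Each of them is equivariant for $K\times\bG_m$, where $t\in\bG_m$ acts by the scalar $t^2$; see the proof of~\cite[Lemma 1.1]{LTVX}. We set
\[
S=\bigoplus_{i\in\Pi}S_i,\qquad E=\bigoplus_{k\geq0}E^k,\qquad E^k=\Hom^k(S,S).
\]
The graded algebra $E$ is a finitely generated module over $H^*(BK)$, which acts centrally, and $E^0=\bC^\Pi$. Let $\bar L_i$ be the one dimensional $E$-module attached to $i\in\Pi$. Let $\on{mod}_0E$ be the category of finite dimensional ungraded $E$-modules that are killed by $E^k$ for $k\gg0$.

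We say that $P\in\cP$ is {\em acyclic} if $\Hom^k(P,S)=0$ for all $k\neq0$. Then $\Hom^k(P,M)=0$ for all $M\in\cP$ and $k\neq0$. In particular $P$ is projective in $\cP$.

\subsection{Nearby cycle sheaves}\label{ssec-nearby}

In~\cite{LTVX} a nearby cycle sheaf $P_\chi\in\cP$ is attached to each nil-supercuspidal datum. Let $\cX$ be the finite set of equivalence classes of such data. We need only the following properties.

\begin{theorem}[{\cite[Theorems B and 3.3]{LTVX}}]\label{thm-LTVX}
{\rm (i)} The sheaves $P_\chi$, $\chi\in\cX$, are acyclic.

{\rm (ii)} The character sheaf $\fF S_i$ is cuspidal if and only if $S_i$ is a quotient of some $P_\chi$.

{\rm (iii)} We have $\Hom(P_\chi,P_{\chi'})=0$ for $\chi\neq\chi'$ in $\cX$.
\end{theorem}

As before we put $\cH_\chi=\End(P_\chi)^\op$. Its simple modules are the non-zero spaces $\Hom(P_\chi,S_i)$.

Suppose that the grading is stable. Then $I=Z_K(\fa)$ is a finite abelian group, $\cX=\hat I/W_\fa$, and the equivariant fundamental group of the regular semisimple locus $\fg_1^{rs}$ is $I\rtimes B_{W_\fa}$, where $B_{W_\fa}$ is the braid group. By~\cite{GVX,VX1,X} we have
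\[
\fF P_\chi\cong\on{IC}(\fg_1^{rs},\cM_\chi),
\]
where $I$ acts on $\cM_\chi$ by the characters in the orbit $W_\fa\chi$. For the trivial character, $\cM_1$ is the regular representation of a Hecke algebra $\cH_{W_\fa}$, viewed as a quotient of $\bC[B_{W_\fa}]$. Since $\fF$ and $\on{IC}$ are fully faithful, we get
\begin{equation}\label{H1}
\cH_1\cong\cH_{W_\fa}.
\end{equation}

\begin{remark}
The formula for $\cM_\chi$ in~\cite{GVX} contains a twist by the character $\det(\,\cdot\,|_{\fg_1})$ of $I$, whose triviality is checked type by type in~\cite{VX1,X}. Here is a direct argument. For $a\in\fa$ regular we have $\fg_1=\fa\oplus[\fg_0,a]\cong\fa\oplus\fg_0$ as $I$-modules. The group $I$ acts trivially on $\fa$, and the connected reductive group $K$ acts on $\fg_0$ with determinant one.
\end{remark}

\subsection{Double affine Hecke algebras}\label{ssec-daha}

Lusztig and Yun~\cite{LY1} decompose $D$ into finitely many orthogonal blocks $D_\xi$. In~\cite{LY3} they attach to each $\xi$ a degenerate DAHA $\bH_\xi$. It is a noetherian algebra of the form $\bC[W_\xi]\otimes R_\xi$, where $R_\xi$ is a polynomial subalgebra and $W_\xi$ is an affine Weyl group acting on $\on{Spec}R_\xi$. The grading determines the parameters of $\bH_\xi$ and a $W_\xi$-orbit in $\on{Spec}R_\xi$. The finitely generated $\bH_\xi$-modules on which $R_\xi$ acts locally finitely form a category which is a direct sum over the $W_\xi$-orbits of weights. Let $\cO_\xi$ be the summand belonging to our orbit. We put
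\[
\bH=\prod_\xi\bH_\xi,\qquad\cO=\bigoplus_\xi\cO_\xi .
\]

\begin{theorem}\label{thm-Liu}
{\rm (i) (\cite{Liu})} There is an equivalence $\cO\simeq\on{mod}_0E$.

{\rm (ii) (\cite{LTVX})} Let $L_i\in\cO$ correspond to $\bar L_i$. Then $L_i$ is finite dimensional if and only if $\fF S_i$ is cuspidal.
\end{theorem}

Let us indicate how (i) is read off from~\cite{Liu}. To each alcove $A$ of $W_\xi$ one attaches, by spiral induction, a semisimple complex $\mathbf I^A$. Up to shift, the simple summands of these complexes are exactly the $S_i$ in $D_\xi$. Liu identifies category $\cO$ with the category of finitely generated smooth modules over the completed Ext algebra of $\bigoplus_A\mathbf I^A$. His Ext groups are equivariant for an extension of $K$ by a two dimensional torus. Correspondingly his DAHA has two central generators, which act as the equivariant parameters of that torus up to additive constants. We specialize the generators to these constants. By Proposition~\ref{prop-purity} below the Leray spectral sequence for the torus degenerates, so that the specialization is the $K$-equivariant Ext algebra. Morita equivalence then gives (i).

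\section{Weights and linear resolutions}

For $P\in\cP$ we regard
\[
\bar L(P)=\Hom(P,S)=\bigoplus_{i\in\Pi}\bar L_i\otimes\Hom(P,S_i)
\]
as a semisimple $E$-module. A graded projective resolution of $\bar L(P)$ is {\em linear} if its $n$-th term is generated in degree $n$. The aim of this section is the following theorem, valid for every grading.

\begin{theorem}\label{thm-linear}
Let $P\in\cP$ be acyclic.

{\rm (i)} The module $\bar L(P)$ has a finite linear projective resolution whose $n$-th term is $\Hom^{*-n}(\gr_nP,S)$. In particular,
\[
\dim\Ext^n_E(\bar L(P),\bar L_j)=[\gr_nP:S_j].
\]

{\rm (ii)} There is an isomorphism of algebras $\Ext^*_E(\bar L(P),\bar L(P))\cong\End(P)^\op$.
\end{theorem}

\subsection{Purity}

We fix an isomorphism $\bar{\mathbb Q}_\ell\cong\bC$. The group $G$, the automorphism $\theta$, an $\mathfrak{sl}_2$-triple for each nilpotent orbit, and the local systems defining the $S_i$ (which have finite monodromy) are all defined over a number field $k_0$. By the comparison theorems we may regard $D$ as a category of $\ell$-adic complexes over $\bar k_0$. We choose a place of $k_0$, prime to $\ell$, at which all these data have good reduction in the sense of~\cite[\S6.1]{BBD}. Let $\mathbb F_q$ be its residue field and let $\sigma\in\on{Gal}(\bar k_0/k_0)$ be a geometric Frobenius element at this place.

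The functor $\sigma^*$ is a t-exact autoequivalence of $D$. A {\em Weil structure} on $M\in D$ is an isomorphism $\sigma^*M\cong M$. If $M$ and $N$ have Weil structures then $\sigma$ acts on $\Hom^k(M,N)$, compatibly with composition. A vector space with an action of $\sigma$ is {\em pure of weight} $k$ if all eigenvalues have absolute value $q^{k/2}$. We give each $S_i$ a Weil structure whose reduction is pure of weight $0$.

The next statement is of a standard kind. We include the proof for completeness.

\begin{prop}\label{prop-purity}
The space $E^k$ is pure of weight $k$.
\end{prop}

\begin{proof}
Let $O$ be the orbit of $e\in\cN_{-1}$ and let $\Sigma=e+(Z_\fg(f)\cap\fg_{-1})$. The action $t\cdot x=t^2\on{Ad}\lambda_e(t)^{-1}x$ contracts $\Sigma$ to $e$, and the map $K\times\Sigma\to\fg_{-1}$ is smooth. Hence $S_i|_\Sigma$ is pure of weight $0$ and $\bG_m$-equivariant, and the restriction map $H^k(\Sigma,S_i)\to H^k(S_i)_e$ is bijective. Its source has weights $\geq k$ and its target has weights $\leq k$ by~\cite[5.1.14]{BBD}. So $H^k(S_i)_e$ is pure of weight $k$. By Verdier duality the same is true of $H^k(i_O^!S_j)_e$, where $i_O$ is the inclusion of $O$.

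The stratification by orbits gives a spectral sequence converging to $\Hom^*(S_i,S_j)$ with terms $\Hom^*(i_O^*S_i,i_O^!S_j)$. Let $Z=Z_K(e)$. The term for $O$ is in turn the abutment of a spectral sequence with terms
\begin{equation}\label{orbit-terms}
\Big(H^a(BZ^0)\otimes\Hom\big(H^b(S_i)_e,H^c(i_O^!S_j)_e\big)\Big)^{Z/Z^0}
\end{equation}
in total degree $a-b+c$. As $H^a(BZ^0)$ is pure of weight $a$, the space~\eqref{orbit-terms} is pure of weight $a-b+c$. The proposition follows.
\end{proof}

Purity forces both spectral sequences to degenerate. Hence the power series
\begin{equation}\label{hilbert}
\mathbf e_{ij}(t)=\sum_k\dim\Hom^k(S_i,S_j)\,t^k
\end{equation}
are obtained by adding up the dimensions of the spaces~\eqref{orbit-terms}. They are thus determined by the stabilizers $Z$ and the local intersection cohomology of the orbit closures.

\subsection{Proof of Theorem~\ref{thm-linear}}

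Let us write $M_n=\rad^nP$, $G_n=\gr_nP$, and $h^k(M)=\Hom^k(M,S)$. Composition makes $h^*(M)$ a graded $E$-module. If $M$ is semisimple then
\begin{equation}\label{semisimple}
h^*(M)=E\otimes_{E^0}h^0(M)
\end{equation}
is projective and generated in degree $0$.

We write $G_0$ as a direct sum of copies of the $S_i$ and give it the resulting Weil structure. Now $P$ is a projective cover of $G_0$ and $\sigma^*P$ is a projective cover of $\sigma^*G_0$. So the Weil structure lifts to $P$, and it induces Weil structures on all $M_n$ and $G_n$.

{\em Step 1: $h^k(G_n)$ is pure of weight $k+n$.} By~\eqref{semisimple} and Proposition~\ref{prop-purity}, for each $n$ it suffices to treat $k=0$. The case $n=0$ holds by construction. Consider the exact sequence
\begin{equation}\label{two-layers}
0\to G_{n+1}\to M_n/M_{n+2}\to G_n\to0 .
\end{equation}
Every morphism from the middle term to $S$ kills its radical $G_{n+1}$. Hence the connecting map $h^0(G_{n+1})\to h^1(G_n)$ is injective, and we conclude by induction on $n$.

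It follows that $h^k(M_n)$ has weights $\geq k+n$.

{\em Step 2: the map $h^*(G_n)\to h^*(M_n)$ is surjective.} For $n=0$ this is the acyclicity of $P$. Assume it for $n$. Then the long exact sequence of $0\to M_{n+1}\to M_n\to G_n\to0$ breaks into short exact sequences
\begin{equation}\label{short}
0\to h^{k}(M_{n+1})\to h^{k+1}(G_n)\to h^{k+1}(M_n)\to0 .
\end{equation}
So $h^k(M_{n+1})$ is pure of weight $k+n+1$. In the exact sequence
\[
h^k(G_{n+1})\to h^k(M_{n+1})\to h^k(M_{n+2})
\]
the last term has weights $\geq k+n+2$. The second arrow is therefore zero and the first is surjective.

{\em Step 3: the resolution.} Splicing the sequences~\eqref{short}, we obtain an exact complex of graded $E$-modules
\[
\cdots\to C_2\to C_1\to C_0\to h^*(P)=\bar L(P)\to0,\qquad C_n=h^{*-n}(G_n).
\]
Its differential is composition with the class $G_n\to G_{n+1}[1]$ of~\eqref{two-layers}. The complex is finite since $P$ has finite length, and it is a linear projective resolution by~\eqref{semisimple}. By linearity the differentials of $\Hom_E(C_\bullet,\bar L_j)$ vanish. This proves (i), and it also gives
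\begin{equation}\label{ext-layers}
\Ext^n_E(\bar L(P),\bar L(P))=\Hom_{E^0}(h^0(G_n),h^0(G_0))=\Hom(G_0,G_n).
\end{equation}

{\em Step 4: the product.} Let $J^n=\Hom(P,M_n)\subset\End(P)$. An element $\varphi\in J^n$ maps $M_k$ into $M_{k+n}$ for every $k$. So the $J^n$ form a multiplicative filtration, and since $P$ is projective,
\[
J^n/J^{n+1}=\Hom(P,G_n)=\Hom(G_0,G_n).
\]
The element $\varphi$ maps the sequence~\eqref{two-layers} with index $k$ to the one with index $k+n$. Hence the induced maps $G_k\to G_{k+n}$ define a chain map $C_{\bullet+n}\to C_\bullet$. Under~\eqref{ext-layers} the class of this chain map is the image of $\varphi$ in $J^n/J^{n+1}$. The construction reverses composition, and composition of chain maps computes the Yoneda product. (The other customary sign convention for this product gives an isomorphic algebra: rescale degree $n$ by $(-1)^{n(n-1)/2}$.) We conclude that
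\[
\Ext_E^*(\bar L(P),\bar L(P))\cong\Big(\bigoplus_nJ^n/J^{n+1}\Big)^\op .
\]

Finally, $\sigma$ acts on $\End(P)$ by an algebra automorphism preserving the $J^n$. By~\eqref{ext-layers} and Step 1 the space $J^n/J^{n+1}$ is pure of weight $-n$. Grouping the generalized eigenspaces of $\sigma$ by weight, we obtain an algebra grading of $\End(P)$ which splits the filtration. So $\End(P)$ is isomorphic to its associated graded algebra, and (ii) follows.\qed

\section{Invariant systems and the Koszul property}

In this section we assume that the grading is locally free. Recall that a non-negatively graded algebra with semisimple degree zero part is {\em Koszul} if that part has a linear projective resolution.

\begin{theorem}\label{thm-koszul}
Each $S_i$ has a projective cover $P_i$ in $\cP$, and $P_i$ is acyclic. Let $A=\End(\bigoplus_iP_i)^\op$, so that $\cP\simeq A\text{\rm -mod}$.

{\rm (i)} The realization functor $D^b(\cP)\to D^b_K(\cN_{-1})$ is an equivalence.

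{\rm (ii)} The algebra $E$ is Koszul and $A\cong\Ext^*_E(E^0,E^0)$. With this grading $A$ is Koszul, and its Yoneda algebra is $E$.

{\rm (iii)} Let $\mathbf p_{ij}(t)=\sum_n[\gr_nP_i:S_j]\,t^n$ and let $\mathbf e(t)$ be the matrix~\eqref{hilbert}. Then $\mathbf p(t)=\mathbf e(-t)^{-1}$.
\end{theorem}

We construct the $P_i$ as $\cD$-modules. Let $\cD$ be the Weyl algebra of $\fg_{-1}$ and let $\eu\in\cD$ be the Euler vector field. As $\cN_{-1}$ has finitely many orbits, coherent $K$-equivariant $\cD$-modules supported on it are regular holonomic. We identify them with the objects of $\cP$ by the Riemann--Hilbert correspondence, which also identifies the Ext groups in the two equivariant derived categories. For an irreducible representation $V$ of $K$ and an equivariant $\cD$-module $M$ we put $M^V=\Hom_K(V,M)$.

If $M\in\cP$ is simple, then it is $K\times\bG_m$-equivariant. Hence $\eu$ acts semisimply on $M^V$, with eigenspaces $M^V_n$, $n\in\frac12\bZ$.

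\begin{lemma}\label{lemma-bounded}
For $M\in\cP$ simple we have $M^V_n=0$ for $n\gg0$.
\end{lemma}

\begin{proof}
Choose a $K\times\bG_m$-stable good filtration on $M$. The associated graded module $\bar M$ is finitely generated over $\bC[\fg_{-1}\times\fg_1]$. It is supported on the union of the conormal bundles of the nilpotent orbits,
\begin{equation}\label{conormal}
\Lambda=\{(x,y)\in\cN_{-1}\times\fg_1\mid[x,y]=0\}.
\end{equation}
The space $\bar M^V$ has the same $\bG_m$-weights as $M^V$. It is a finitely generated module over $\bC[\fg_{-1}\times\fg_1]^K$, and this algebra is generated by finitely many bihomogeneous elements.

Let $\phi$ be such a generator, of degree $a$ in $x$ and $b$ in $y$. It raises the eigenvalues of $\eu$ by $a-b$. For $(x,y)\in\Lambda$ we have
\[
\phi(x,y)=t^{2a}\phi(x,\on{Ad}\lambda_x(t)y),
\]
and $\on{Ad}\lambda_x(t)y$ has a limit as $t\to0$ because $y\in Z_\fg(x)$. So if $a>0$ then $\phi$ vanishes on $\Lambda$ and acts nilpotently on $\bar M$. Thus every generator either acts nilpotently or does not raise eigenvalues. The lemma follows.
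\end{proof}

\begin{prop}\label{prop-acyclic}
For every $V$ and $n$ there is an acyclic $P_{V,n}\in\cP$ such that $\Hom(P_{V,n},M)\cong M^V_n$ for all simple $M\in\cP$.
\end{prop}

\begin{proof}
By Lemma~\ref{lemma-bounded} we can fix an integer $N\geq1$ such that $M^V_{n'}=0$ for all simple $M$ and all $n'\geq n+N$.

The action of $K$ gives a homomorphism $U(\fg_0)\to\cD$. Let $\mu_1,\dots,\mu_p$, $p=\dim K$, be the symbols of a basis of $\fg_0$. The common zero set of the homogeneous polynomials
\begin{equation}\label{regular}
\mu_1,\dots,\mu_p,\ f_1^N,\dots,f_r^N
\end{equation}
on $\fg_{-1}\times\fg_1$ is the variety $\Lambda$ of~\eqref{conormal}. It has codimension $\dim\fg_{-1}$, which equals $p+r$ by~\eqref{locally-free}. Hence~\eqref{regular} is a regular sequence.

Consider the equivariant $\cD$-module $Q_V=\cD\otimes_{U(\fg_0)}V$ and the Chevalley--Eilenberg complex $\cD\otimes\bigwedge^\bullet\fg_0\otimes V$. For the order filtration, the associated graded complex is the Koszul complex of $\mu_1,\dots,\mu_p$ tensored with $V$. Therefore the Chevalley--Eilenberg complex is a resolution of $Q_V$, and the associated graded module of $Q_V$ is
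\begin{equation}\label{grQ}
\bC[\fg_{-1}\times\fg_1]/(\mu_1,\dots,\mu_p)\otimes V .
\end{equation}

We now use the description of the equivariant derived category of $\cD$-modules by equivariant complexes~\cite[\S\S1--2]{BL}. The Chevalley--Eilenberg complex is the equivariant complex freely generated by the $K$-module $V$. Morphisms from it to $M[k]$ in the equivariant derived category are therefore given by $\Ext^k_K(V,M)$. As $K$ is reductive, we obtain
\begin{equation}\label{QV}
\Hom^0(Q_V,M)=M^V,\qquad\Hom^k(Q_V,M)=0\quad\text{for }k\neq0 .
\end{equation}

The algebra $\cD^K$ acts on $Q_V$ by right multiplication, and by~\eqref{QV} this induces its usual action on $M^V$. Let $\bigoplus_{J\subset\{1,\dots,r\}}Q_V$ be the Koszul complex of the commuting operators $f_1^N,\dots,f_r^N$. They form a regular sequence on~\eqref{grQ}, so this complex is a resolution of
\[
Q=Q_V\Big/\sum_jQ_Vf_j^N .
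\]
The characteristic variety of $Q$ is contained in $\Lambda$, so $Q\in\cP$. By~\eqref{QV}, the groups $\Hom^*(Q,M)$ are the cohomology of the Koszul complex $\bigoplus_JM^V$ of the $f_j^N$ acting on $M^V$, with the summand $J$ in degree $|J|$.

Put $d_J=\sum_{j\in J}d_j$. We have $f_j^N\cdot\eu=(\eu-Nd_j)f_j^N$. Hence right multiplication by $\eu-Nd_J$ on the summand $J$ is a chain endomorphism of the resolution, and it induces an endomorphism $\varepsilon$ of $Q$. Since $\End(Q)$ is finite dimensional, the generalized $n$-eigenspace of $\varepsilon$ is a direct summand of $Q$. We call it $P_{V,n}$. For $M$ simple, $\Hom^*(P_{V,n},M)$ is the cohomology of the corresponding summand
\[
\bigoplus_JM^V_{n+Nd_J}
\]
of the Koszul complex. By the choice of $N$ all terms with $J\neq\emptyset$ vanish. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-koszul}]
For each $i$ there are $V$ and $n$ with $(S_i)^V_n\neq0$. Then $S_i$ is a quotient of the acyclic object $P_{V,n}$, and a suitable indecomposable summand of $P_{V,n}$ is the required $P_i$.

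Thus $\cP$ has enough acyclic objects. By dimension shifting the maps $\Ext^k_\cP(M,M')\to\Hom^k(M,M')$ are bijective for all $M,M'\in\cP$, which gives (i).

We apply Theorem~\ref{thm-linear} to $P=\bigoplus_iP_i$, for which $\bar L(P)=E^0$. It shows that $E$ is Koszul and that $A\cong\Ext^*_E(E^0,E^0)$. The Yoneda algebra of a Koszul algebra is Koszul~\cite[\S\S2.9--2.10]{BGS}, and the Yoneda algebra of $A$ is $\Ext^*_\cP(S,S)=E$ by (i). This proves (ii).

The graded Euler characteristic of the resolution of $\bar L(P_i)=\bar L_i$ gives $\sum_l\mathbf p_{il}(-t)\mathbf e_{lj}(t)=\delta_{ij}$, which is (iii).
\end{proof}

\begin{remark}
Some hypothesis on the grading is needed. For $m=1$ the category $\cP$ is semisimple, while the skyscraper sheaf at the origin has Ext algebra $H^*(BG)$. So (i) fails in that case.
\end{remark}

\section{Yoneda algebras of double affine Hecke algebras}

We now transport the preceding results to $\bH$. All Ext groups over an algebra are taken in the category of all its modules. For $\chi\in\cX$ let
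\[
F_\chi=\bigoplus_{i\in\Pi}L_i\otimes\Hom(P_\chi,S_i)\ \in\cO .
\]
By Theorems~\ref{thm-LTVX} and~\ref{thm-Liu} these modules are finite dimensional, and every finite dimensional simple object of $\cO$ is a summand of exactly one of them.

\begin{theorem}\label{thm-yoneda}
Let $\theta$ be any automorphism of $G$ of finite order.

{\rm (i)} There is an isomorphism of algebras $\Ext^*_\bH(F_\chi,F_\chi)\cong\cH_\chi$. For $\chi\neq\chi'$ we have $\Ext^*_\bH(F_\chi,F_{\chi'})=0$.

{\rm (ii)} For all $j\in\Pi$ we have $\dim\Ext^n_\bH(F_\chi,L_j)=[\gr_nP_\chi:S_j]$.

{\rm (iii)} Consider the full subcategory of $D^b(\bH\text{\rm -Mod})$ of complexes whose cohomology modules are finite dimensional and lie in $\cO$. It is equivalent to the category of perfect right dg modules over $\prod_\chi\cH_\chi$, with the grading given by {\rm (i)} and zero differential.
\end{theorem}

\begin{theorem}\label{thm-duality}
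Suppose that the grading is locally free, for example stable. Let $L=\bigoplus_{i\in\Pi}L_i$. Then $\cO\simeq\on{mod}_0E$ with $E$ Koszul, and
\[
\on{Perv}_K(\cN_{-1})\simeq\Ext^*_\bH(L,L)\text{\rm -mod}.
\]
Moreover, for all $i,j\in\Pi$,
\[
\sum_n\dim\Ext^n_\bH(L_i,L_j)\,t^n=\sum_n[\gr_nP_i:S_j]\,t^n=\big(\mathbf e(-t)^{-1}\big)_{ij}.
\]
\end{theorem}

For the proofs we need to compare Ext groups in several categories.

\begin{lemma}\label{lemma-ext}
The functor $D^b(\cA)\to D^b(B\text{\rm -Mod})$ is fully faithful in the following two cases.

{\rm (a)} $B=E$ and $\cA=\on{mod}_0E$.

{\rm (b)} $B$ is a noetherian algebra, free as a right module over a finitely generated commutative subalgebra $R$, and $R$ acts locally finitely on $B\otimes_RY$ for every finite dimensional $R$-module $Y$. The category $\cA$ consists of the finitely generated $B$-modules on which $R$ acts locally finitely.
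\end{lemma}

\begin{proof}
In both cases $\cA$ is a Serre subcategory. Let $M,M'\in\cA$ and $k>0$. By the effaceability criterion (cf.~\cite[3.1.16]{BBD}) it suffices to show that each class in $\Ext^k_B(M,M')$ is killed by pulling back along some epimorphism onto $M$ in $\cA$.

In case (a) let $\fm\subset H^*(BK)$ be a power of the augmentation ideal which kills $M$. In case (b) let $\fm\subset R$ be an ideal of finite codimension which kills a finite set of generators of $M$. In both cases the modules $X_n=B/B\fm^n$ lie in $\cA$, and for some $a$ there are compatible surjections $X_n^{\oplus a}\to M$, $n\geq1$. So it is enough to prove that
\[
\varinjlim_n\Ext^k_B(X_n,M')=0 .
\]
In case (a) this limit is the $k$-th derived functor of $\fm$-torsion, evaluated on the torsion module $M'$. It vanishes because, by the Artin--Rees lemma, injective hulls of torsion $E$-modules are torsion. In case (b) it equals $\varinjlim\Ext^k_R(R/\fm^n,M')$, the local cohomology $H^k_\fm(M')$. This vanishes because $M'$ is a union of $R$-modules of finite length.
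\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm-yoneda} and~\ref{thm-duality}]
We apply Lemma~\ref{lemma-ext}(a), and Lemma~\ref{lemma-ext}(b) with $B=\bH_\xi$, $R=R_\xi$. Together with Theorem~\ref{thm-Liu} this gives fully faithful functors
\begin{equation}\label{roof}
D^b(\bH\text{-Mod})\ \longleftarrow\ D^b(\cO)\simeq D^b(\on{mod}_0E)\ \longrightarrow\ D^b(E\text{-Mod}),
\end{equation}
under which $L_i$ corresponds to $\bar L_i$ and $F_\chi$ to $\bar L(P_\chi)$. Theorem~\ref{thm-duality} now follows from Theorems~\ref{thm-koszul} and~\ref{thm-linear}.

The $P_\chi$ are acyclic by Theorem~\ref{thm-LTVX}(i). So Theorem~\ref{thm-linear} gives the isomorphism in Theorem~\ref{thm-yoneda}(i) and the formula in (ii). If $S_j$ is a quotient of the projective object $P_{\chi'}$ and $\chi\neq\chi'$, then $S_j$ is not a composition factor of $P_\chi$, by Theorem~\ref{thm-LTVX}(iii). The vanishing in (i) therefore follows from (ii).

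The category in (iii) is the thick subcategory generated by $\bigoplus_\chi F_\chi$. By~\eqref{roof} it is equivalent to the thick subcategory generated by $\bar L(P)$, where $P=\bigoplus_\chi P_\chi$. By derived Morita theory the latter is the category of perfect right modules over the dg algebra $\End_E(C_\bullet)$, where $C_\bullet$ is the linear resolution of $\bar L(P)$. This dg algebra has a second grading, coming from that of $E$, and by linearity its cohomology in degree $n$ lies in second degree $-n$. Truncate the part of second degree $-n$ by $\tau_{\leq n}$, for all $n$. The result is a dg subalgebra which maps quasi-isomorphically both to $\End_E(C_\bullet)$ and to its cohomology. So $\End_E(C_\bullet)$ is formal, and (iii) follows from (i).
\end{proof}

\section{Rational Cherednik algebras}

Let $T\subset G$ be a maximal torus with Lie algebra $\ft$, Weyl group $W$ and coroot lattice $\check Q$. We fix positive roots and write $\check\rho$ for half the sum of the positive coroots. In this section $m$ is a regular elliptic number of $W$, $\nu=1/m$, and $\theta=\on{Int}\check\rho(e^{2\pi\mathbf i/m})$. Up to conjugacy these are the stable inner automorphisms, and $W_\fa$ is the centralizer in $W$ of a regular element of order $m$; see~\cite{RLYG}.

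The rational Cherednik algebra $\Hrat$ is the algebra of operators on $\on{Sym}(\ft)$ generated by $W$, by multiplication by $\ft$, and by the Dunkl operators
\[
T_y=\partial_y-\nu\sum_{\alpha>0}\frac{\langle y,\check\alpha\rangle}{\check\alpha}(1-s_\alpha),\qquad y\in\ft^* .
\]
The spherical module $L(\triv)$ is the simple quotient of $\on{Sym}(\ft)$. It is finite dimensional by~\cite{VV}. Form the graph whose vertices are the finite dimensional simple $\Hrat$-modules, two of them being joined if there is a non-zero Ext group between them. Let $\cB$ be the connected component of $L(\triv)$. By the {\em principal block} of $\cH_{W_\fa}$ we mean the block of the trivial representation of $B_{W_\fa}$.

\begin{theorem}\label{thm-rational}
There is a bijection $\pi\mapsto L_\pi$ from the simple modules in the principal block of $\cH_{W_\fa}$ to $\cB$, which takes the trivial representation to $L(\triv)$. For $F=\bigoplus_\pi L_\pi^{\oplus\dim\pi}$, the algebra $\Ext^*_{\Hrat}(F,F)$ is isomorphic to the principal block of $\cH_{W_\fa}$.
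\end{theorem}

\begin{corollary}
The total dimension of $\Ext^*_{\Hrat}(L_\pi,L_{\pi'})$ is the Cartan invariant of $\cH_{W_\fa}$ given by the multiplicity of $\pi'$ in the projective cover of $\pi$.
\end{corollary}

\subsection{The trigonometric algebra}

The group $\Waff=\check Q\rtimes W$ acts on $\ft$. Let $\alpha_i$ be the simple affine roots, viewed as affine functions on $\ft$, with reflections $s_i$ and fundamental alcove $A_0$. Let $\Htr=\bC[\ft]\otimes\bC[\Waff]$ be the algebra with the relations
\begin{equation}\label{trig}
s_i\phi-s_i(\phi)s_i=\nu\,\frac{\phi-s_i(\phi)}{\alpha_i},\qquad\phi\in\bC[\ft].
\end{equation}
Note that $s_i\mapsto-s_i$ changes the sign of $\nu$ and does not affect weights.

Let $\delta\in\cP$ be the skyscraper sheaf at the origin. It lies in the principal Lusztig--Yun block $\xi_0$. We have $\bH_{\xi_0}=\Htr$, and the weights of $\cO_{\xi_0}$ form the orbit $\Waff\cdot\nu\check\rho$. By the construction in~\cite{LY3,Liu}, a point $\lambda$ is a weight of $L_i$ if and only if a shift of $S_i$ is a summand of $\mathbf I^{w^{-1}A_0}$ for some $w\in\Waff$ with $\lambda=w(\nu\check\rho)$. If $\lambda\in\bar A_0$, then $\nu\check\rho$ lies in the closure of $w^{-1}A_0$. The spiral attached to such an alcove has zero component in degree $-1$, so that $\mathbf I^{w^{-1}A_0}$ is supported at the origin. Hence
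\begin{equation}\label{alcove}
\text{if $L_i\in\cO_{\xi_0}$ has a weight in $\bar A_0$, then $S_i=\delta$.}
\end{equation}

We write $e^\mu\in\Htr$ for the translation by $\mu\in\check Q$. These elements span the coordinate ring $\bC[\check T]$ of the dual torus. Let $M$ be an $\Hrat$-module on which $\ft$ acts locally nilpotently. It becomes an $\Htr$-module if we let $e^\mu$ act by $\exp(\mu)$ and $y\in\ft^*\subset\bC[\ft]$ by
\begin{equation}\label{cherednik}
T_y-\nu\sum_{\alpha>0}\langle y,\check\alpha\rangle\Big(\frac1{1-e^{-\check\alpha}}-\frac1{\check\alpha}\Big)(1-s_\alpha)+\nu\langle y,\check\rho\rangle .
\end{equation}
Here the expression in large parentheses is a power series in $\check\alpha$, and~\eqref{cherednik} is Cherednik's trigonometric Dunkl operator; see~\cite{Ch} and~\cite[\S7]{BEG}. The formulas can be solved for $\mu$ and $T_y$. So they identify such $\Hrat$-modules with the $\Htr$-modules on which all $e^\mu-1$ act locally nilpotently.

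\begin{lemma}\label{lemma-rat-trig}
{\rm (i)} For finite dimensional $\Hrat$-modules we have $\Ext^*_{\Hrat}=\Ext^*_{\Htr}$, compatibly with Yoneda products.

{\rm (ii)} The set $\cB$ is a connected component of the analogous graph of finite dimensional simple $\Htr$-modules.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lemma-ext}(b) to $\on{Sym}(\ft)\subset\Hrat$ and to $\bC[\check T]\subset\Htr$. In both cases $B$ is free over $R$ by the PBW theorem, and the adjoint action of $R^W$ on $B$ is locally nilpotent. The latter fact gives the local finiteness hypothesis. It also shows that $\cA$ is a direct sum indexed by the maximal ideals of $R^W$. We have just identified the summand at $0\in\ft^*/W$ for $\Hrat$ with the summand at $1\in\check T/W$ for $\Htr$. Every finite dimensional $\Hrat$-module lies in the former, because $\ft$ shifts the eigenvalues of the Euler element. Both statements follow.
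\end{proof}

\begin{lemma}\label{lemma-spherical}
The $\Htr$-module $L(\triv)$ lies in $\cO_{\xi_0}$ and corresponds to $\delta$.
\end{lemma}

\begin{proof}
The image $v\in L(\triv)$ of $1$ is $W$-invariant and is killed by the $T_y$. By~\eqref{cherednik} it has weight $\nu\check\rho$. So the simple module $L(\triv)$ lies in $\cO_{\xi_0}$.

The standard $\mathfrak{sl}_2$-triple in $\Hrat$ integrates to an action of $SL(2)$ on $L(\triv)$. Its Weyl element commutes with $W$ and exchanges $\ft$ with the span of the $T_y$; see~\cite{BEG}. It takes $v$ to a $W$-invariant vector $v'$ killed by $\ft$, that is, to a $\Waff$-invariant vector. Thus $L(\triv)=\bC[\ft]v'\cong\bC[\ft]/\mathfrak b$ for an ideal $\mathfrak b$, whose zeros are the weights of $L(\triv)$. By~\eqref{trig} this ideal is stable under the operators
\[
\phi\mapsto s_i(\phi)+\nu\,\frac{\phi-s_i(\phi)}{\alpha_i}.
\]
Let $\lambda$ be a weight with $\alpha_i(\lambda)<0$ and let $\phi\in\mathfrak b$. Evaluating at $\lambda$ we get
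\[
\phi(s_i\lambda)\Big(1-\frac{\nu}{\alpha_i(\lambda)}\Big)=0 .
\]
Since $\nu>0$, it follows that $s_i\lambda$ is again a weight. Finitely many such reflections take $\nu\check\rho$ into $\bar A_0$. We conclude by~\eqref{alcove}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-rational} and its corollary]
By Lemma~\ref{lemma-ext}(b) there are no Ext groups between finite dimensional $\Htr$-modules whose weights lie in different $\Waff$-orbits. Together with Lemmas~\ref{lemma-rat-trig} and~\ref{lemma-spherical}, this shows that $\cB$ is a connected component of the graph of finite dimensional simple objects of $\cO$, namely the one containing the module attached to $\delta$.

Let $L_i$ and $L_j$ be finite dimensional, and let $P_i$, $P_j$ be the projective covers of $S_i$, $S_j$. They are summands of nearby cycle sheaves, hence acyclic. By Theorem~\ref{thm-linear}(i) and~\eqref{roof},
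\begin{equation}\label{cartan}
\dim\Ext^*_\bH(L_i,L_j)=[P_i:S_j]=\dim\Hom(P_j,P_i).
\end{equation}
So, under~\eqref{bijection}, the connected components of the graph are the blocks of the algebra $\prod_\chi\cH_\chi$.

As $L(\triv)$ is finite dimensional, $\delta$ is a quotient of some $P_\chi$. The Fourier transform of $\delta$ is the constant sheaf, so $\cM_\chi$ has the trivial representation of $I\rtimes B_{W_\fa}$ as a quotient. This forces $\chi=1$. Under~\eqref{H1} the module $\Hom(P_1,\delta)$ is the trivial representation of $B_{W_\fa}$. Thus $\cB$ corresponds to the principal block of $\cH_{W_\fa}$.

Let $P$ be the summand of $P_1$ cut out by the idempotent of this block. Then $F$ corresponds to $\bar L(P)$, and $\End(P)^\op$ is the principal block. The theorem follows from Theorem~\ref{thm-linear}(ii), from~\eqref{roof} and from Lemma~\ref{lemma-rat-trig}(i). The corollary follows from~\eqref{cartan}.
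\end{proof}

\subsection{Examples}

Let $m$ be the Coxeter number and let $n=\dim\ft$. By~\cite[\S4]{VX1} we have
\[
\cH_{W_\fa}=\bC[x]\Big/\Big((x-1)\prod_{i=1}^n(x^{n_i}-1)\Big),
\]
where the $n_i$ are the coefficients of the highest root. The principal block is $\bC[x]/(x-1)^{n+1}$. On the other side $L(\triv)$ is one dimensional, and the Koszul resolution of $\Hrat$ identifies its self-extensions with $(\bigwedge^*(\ft\oplus\ft^*))^W$. This space is one dimensional in each of the degrees $0,2,\dots,2n$, in agreement with Theorem~\ref{thm-rational}.

Let $m=2$, so that $-1\in W$ and $W_\fa=W$. The Hecke relation is $(x-1)^2=0$ for every reflection~\cite{VX1,X}. Hence the principal block of the Iwahori--Hecke algebra of $W$ at $q=-1$ is a Yoneda algebra of finite dimensional modules over the rational Cherednik algebra of the same group at $\nu=1/2$.

Finally, let $G$ be of type $E_8$. For the values of $m$ with $\dim\fa\geq2$ the algebras $\cH_{W_\fa}$ are as follows~\cite{X}. In each case $\Ext^*_{\Hrat}(F,F)$ is the principal block of the algebra listed.
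\[
\begin{array}{c|c|l}
m&W_\fa&\text{Hecke relations}\\
\hline
2&W(E_8)&(x-1)^2\\
3&G_{32}&(x-1)^3\\
4&G_{31}&(x-1)^2\\
5&G_{16}&(x-1)^5\\
6&G_{32}&(x-1)^2(x+1)\\
8&G_{9}&(x-1)^4,\ \ (x-1)^2\\
10&G_{16}&(x-1)^3(x+1)^2\\
12&G_{10}&(x-1)^2(x+1),\ \ (x-1)^3(x+1)
\end{array}
\]

\begin{thebibliography}{RLYG}

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, Faisceaux pervers. Ast\'erisque 100 (1982).

\bibitem[BGS]{BGS} A. Beilinson, V. Ginzburg and W. Soergel, Koszul duality patterns in representation theory. J. Amer. Math. Soc. 9 (1996), 473--527.

\bibitem[BNS]{BNS} G. Bellamy, T. Nevins and J. T. Stafford, Invariant holonomic systems on symmetric spaces and other polar representations. Preprint, 2021.

\bibitem[BEG]{BEG} Y. Berest, P. Etingof and V. Ginzburg, Finite dimensional representations of rational Cherednik algebras. Int. Math. Res. Not. (2003), 1053--1088.

\bibitem[BL]{BL} J. Bernstein and V. Lunts, Localization for derived categories of $(\fg,K)$-modules. J. Amer. Math. Soc. 8 (1995), 819--856.

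\bibitem[Ch]{Ch} I. Cherednik, Double affine Hecke algebras. London Math. Soc. Lecture Note Series 319, Cambridge University Press, 2005.

\bibitem[CS]{CS} C. Cunningham and J. Steele, Koszul duality for generalized Steinberg representations of $p$-adic groups. Preprint, 2024.

\bibitem[GVX]{GVX} M. Grinberg, K. Vilonen and T. Xue, Nearby cycle sheaves for stable polar representations. Preprint, 2020.

\bibitem[HK]{HK} R. Hotta and M. Kashiwara, The invariant holonomic system on a semisimple Lie algebra. Invent. Math. 75 (1984), 327--358.

\bibitem[Liu]{Liu} W. Liu, Generalised Springer correspondence for $\bZ/m$-graded Lie algebras. arXiv:1806.10791.

\bibitem[LTVX]{LTVX} W. Liu, C.-C. Tsai, K. Vilonen and T. Xue, Cuspidal character sheaves on graded Lie algebras. arXiv:2409.04030.

\bibitem[Lo]{Lo} I. Losev, Proof of Varagnolo--Vasserot conjecture on cyclotomic categories $\cO$. Selecta Math. 22 (2016), 631--668.

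\bibitem[LY1]{LY1} G. Lusztig and Z. Yun, $\bZ/m$-graded Lie algebras and perverse sheaves, I. arXiv:1602.05244.

\bibitem[LY3]{LY3} G. Lusztig and Z. Yun, $\bZ/m\bZ$-graded Lie algebras and perverse sheaves, III: graded double affine Hecke algebra. arXiv:1607.07916.

\bibitem[RLYG]{RLYG} M. Reeder, P. Levy, J.-K. Yu and B. Gross, Gradings of positive rank on simple Lie algebras. Transform. Groups 17 (2012), 1123--1190.

\bibitem[RSVV]{RSVV} R. Rouquier, P. Shan, M. Varagnolo and E. Vasserot, Categorifications and cyclotomic rational double affine Hecke algebras. Invent. Math. 204 (2016), 671--786.

\bibitem[So]{So} W. Soergel, Kategorie $\cO$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe. J. Amer. Math. Soc. 3 (1990), 421--445.

\bibitem[TX]{TX} M.-T. Q. Trinh and T. Xue, Level-rank dualities from $\Phi$-cuspidal pairs and affine Springer fibers. arXiv:2311.17106.

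\bibitem[VV]{VV} M. Varagnolo and E. Vasserot, Finite-dimensional representations of DAHA and affine Springer fibers: the spherical case. Duke Math. J. 147 (2009), 439--540.

\bibitem[Va]{Va} E. Vasserot, Induced and simple modules of double affine Hecke algebras. Duke Math. J. 126 (2005), 251--323.

\bibitem[VX1]{VX1} K. Vilonen and T. Xue, Character sheaves for graded Lie algebras: stable gradings. arXiv:2012.08111.

\bibitem[VX2]{VX2} K. Vilonen and T. Xue, Invariant systems and character sheaves for graded Lie algebras. arXiv:2111.08403.

\bibitem[Vin]{Vin} E. B. Vinberg, The Weyl group of a graded Lie algebra. Math. USSR Izv. 10 (1976), 463--495.

\bibitem[We]{We} B. Webster, Koszul duality between Higgs and Coulomb categories $\cO$. arXiv:1611.06541.

\bibitem[X]{X} T. Xue, Cuspidal character sheaves on graded exceptional Lie algebras: stable gradings. arXiv:2605.21039.

\end{thebibliography}

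\end{document}
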